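# ON CHAOS IN THE ROTATION OF A HEAVY RIGID BODY ABOUT A FIXED POINT

Claude

*Autonomous unpublished manuscript*

## § 1.

A heavy rigid body with one fixed point moves according to the Euler–Poisson equations

$$\dot M=M\times JM+N\times r,\qquad \dot N=N\times JM. \tag{1}$$

All vectors are referred to the principal axes at the fixed point, and:

- $J=\operatorname{diag}(1/A,1/B,1/C)$, where $A,B,C$ are the moments of inertia; as for every real body, they are positive and none exceeds the sum of the other two;
- $r$ is the position of the centre of gravity, multiplied by the weight;
- $M$ is the angular momentum and $N$ the upward unit vertical.

The energy $H=\frac12M\cdot JM+N\cdot r$ and the area constant $\chi=M\cdot N$ are conserved. On each connected manifold $X_\chi=\{|N|=1,\ M\cdot N=\chi\}$ the system is Hamiltonian with two degrees of freedom, and its energy levels are compact. Up to the naming of the axes, a further integral is known in three cases:

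1. Euler's, $r=0$;
2. Lagrange's, $A=B$, $r_1=r_2=0$;
3. Kowalevski's, $A=B=2C$, $r_3=0$.

In the case of Goryachev and Chaplygin, $A=B=4C$, $r_3=0$, there is one on $X_0$.

Kowalevski found her case by asking when the general solution is meromorphic in time (*Acta Math.* 12 (1889), 177–232; translation by G. Hesketh, arXiv:2603.07154). Lyapunov completed her argument that there are no others, and Husson showed that no other case has a new algebraic integral. The strongest general results are Ziglin's. He excluded a real-meromorphic integral when $A,B,C$ are distinct (*Trudy Moskov. Mat. Obshch.* 41, 1980). For $A=B$ he excluded one on $X_0$, outside the four cases just named (*Funct. Anal. Appl.* 17, 1983, and 31, 1997). Maciejewski and Przybylska gave another proof for $A=B$ (arXiv:math/0404367).

For a symmetric body these arguments rest on complex variational equations along pendulum motions. They produce no irregular real motion, and they do not apply to an individual $X_\chi$ with $\chi\ne0$. To my knowledge, obstructions in the real dynamics have been found only in special regimes:

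- for distinct moments at high energy (Kozlov, Ziglin, Dovbysh);
- for a small ratio of the moments (Kozlov and Treshchev, 1985–86);
- near Lagrange's case (Dovbysh, *Vestnik Moskov. Univ. Ser. 1*, 1990, no. 3; van der Heijden and Yagasaki, *Z. Angew. Math. Phys.* 65, 2014);
- for $A=B>4C$, $r_3=0$ (Bolotin, *Prikl. Mat. Mekh.* 56, 1992).

Is every body outside the three classical cases actually chaotic? Call a body *chaotic on $X_\chi$* if, for all $h$ in some open interval, the flow on $X_\chi\cap\{H=h\}$ has positive topological entropy.

**Theorem.** *If a body belongs to none of the cases of Euler, Lagrange and Kowalevski, there is $\chi_0>0$ such that it is chaotic on $X_\chi$ whenever $0<|\chi|<\chi_0$. In those three cases it is chaotic on no $X_\chi$.*

A smooth flow without equilibria on a compact three-manifold has a transversal homoclinic orbit if its entropy is positive (Katok, *Publ. Math. IHÉS* 51, 1980; for flows, Lima and Sarig, *J. Eur. Math. Soc.* 21, 2019). Every analytic integral is then constant on that component of the manifold (see Moser, *Stable and Random Motions in Dynamical Systems*). Hence, if a body is chaotic on $X_\chi$, every real-analytic integral on $X_\chi$ is functionally dependent on $H$. This proves the last sentence of the theorem. It also gives a consequence of the first:

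*Outside the three classical cases, none of the manifolds $X_\chi$, $0<|\chi|<\chi_0$, carries a new real-analytic integral.*

The Goryachev–Chaplygin case shows that $\chi=0$ cannot be included in general. The following paragraphs prove the first sentence of the theorem.

## § 2.

I begin with a criterion for chaos near a saddle. For transversal homoclinic orbits along the leading directions it is due to Turaev and Shilnikov (*Soviet Math. Dokl.* 39 (1989), 165–168; see also Bolotin and Treschev, arXiv:1601.06093, § 6.1). I need to allow tangencies and non-leading directions, so I give a proof.

Let $O$ be an equilibrium of an analytic Hamiltonian system with two degrees of freedom, with exponents $\pm\lambda,\pm\mu$, where $0<\lambda<\mu$. Choose analytic coordinates $\xi,\eta\in\mathbb R^2$ in which the local stable and unstable manifolds are $\eta=0$ and $\xi=0$. With $\Lambda=\operatorname{diag}(\lambda,\mu)$ and $\varrho=|\xi|+|\eta|$, we may suppose

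$$\dot\xi=-\Lambda\xi+O(|\xi|\varrho),\quad \dot\eta=\Lambda\eta+O(|\eta|\varrho),\quad H=H(O)-\xi_1\eta_1-\xi_2\eta_2+O(\varrho^3).$$

On the stable manifold $W^s$ we have $\xi(t)=(a_1e^{-\lambda t},0)+o(e^{-\lambda t})$, where $a_1$ is analytic in the initial point. The equation $a_1=0$ defines the strong stable curve, on which $\xi(t)\sim(0,a_2e^{-\mu t})$. If $\mu<2\lambda$, then throughout the local stable manifold

$$\xi(t)=(a_1e^{-\lambda t},a_2e^{-\mu t})+O(e^{-2\lambda t}).$$

Define $b_1,b_2$ likewise on the unstable manifold $W^u$.

Introduce four *gates*, two weak and two strong, each marked $+$ or $-$. An orbit arrives at $O$ through the weak gate $\operatorname{sgn}a_1$ if $a_1\ne0$, and otherwise through the strong gate $\operatorname{sgn}a_2$. Departures are defined in the same way by $b_1,b_2$. Each homoclinic orbit is thus a directed edge between gates.

Call a homoclinic orbit *crossing* if, in a section of the energy level, the trace of $W^u$ meets that of $W^s$ at an isolated point of that orbit and passes from one side to the other. In an analytic family of systems, a crossing orbit has a crossing orbit near it for all nearby parameter values, and weak gates are preserved.

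**(I)** *Suppose that finitely many crossing orbits form a graph with two different simple cycles through a common gate. If any of them uses a strong gate, suppose also that $\mu<\frac32\lambda$ and that every such orbit is transversal. Then the entropy is positive on $H=H(O)-\varepsilon$ for all small $\varepsilon>0$.*

*Proof.* For small $\xi^0,\eta^0$ and any $T>0$ there is a unique local solution with $\xi(0)=\xi^0$, $\eta(T)=\eta^0$. It depends continuously on these data, and

$$|\xi(t)|=O(e^{-\lambda t}),\qquad |\eta(t)|=O(e^{-\lambda(T-t)})$$

(Shilnikov, *Math. USSR-Sb.* 3 (1967), 353–371). Setting $\eta=0$ changes the equation for $\xi$ by $O(|\xi||\eta|)=O(e^{-\lambda T})$, and the resulting flow is contracting. So $\xi(t)$ differs by $O(e^{-\lambda T})$ from the stable orbit through $\xi^0$. The same holds for $\eta$. Evaluating the energy at $t=T/2$ gives

$$H(O)-H=e^{-\lambda T}\bigl(a_1b_1+o(1)\bigr) \tag{1}$$

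and, if $\mu<2\lambda$,

$$H(O)-H=a_1b_1e^{-\lambda T}+a_2b_2e^{-\mu T}+O(e^{-3\lambda T/2}). \tag{2}$$

For each of the given orbits $e$, take short arcs $\eta_e(s)$ and $\xi_e(s')$ in the local unstable and stable manifolds, transversal to the flow and meeting $e$ at $s=0$ and $s'=0$. The flow along $e$ carries $(\xi,\eta_e(s))$ to a point $(\xi_e(s'),\eta)$. Choose a linear form $\pi_e$ such that $s',H,\pi_e\eta$ are coordinates on this second section, and write

$$s'=g_e(s,\xi),\qquad \pi_e\eta=f_e(s,\xi).$$

The function $f_e(s,0)$ changes sign at $s=0$, and the zero is simple if $e$ is transversal. Put $\delta_e=\sqrt\varepsilon$ if $e$ uses a strong gate. Otherwise let $\delta_e$ be a small constant.

Given a periodic path $(e_j)$ in the graph, consider unknowns in the box

$$|s_j|\le\delta_{e_j},\qquad |s_j'|\le L\delta_{e_j},\qquad |T_j-\kappa_j^{-1}\log(1/\varepsilon)|\le K.$$

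Here $\kappa_j$ is $\lambda$ or $\mu$ according as the gate between $e_j$ and $e_{j+1}$ is weak or strong. The constants are fixed in the order $L,\delta_e,K$, and $\varepsilon$ is then taken small. Solve the boundary problem with data $\xi_{e_j}(s_j')$, $\eta_{e_{j+1}}(s_{j+1})$, $T_j$. Let $H_j$ be its energy, and put $\Xi_j=\xi(T_j)$, $Y_j=\eta(0)$. The pieces join into an orbit of the required energy if

$$H(O)-H_j=\varepsilon,\qquad s_j'=g_{e_j}(s_j,\Xi_{j-1}),\qquad f_{e_j}(s_j,\Xi_{j-1})=\pi_{e_j}Y_j. \tag{3}$$

We have $\Xi_j,Y_j=O(\varepsilon^{\lambda/\mu})$, which is $o(\delta_e)$ for every $e$. So, for $L$ large, the difference of the two sides of the second equation has opposite signs on the two faces for $s_j'$. The same holds for the third equation on the faces for $s_j$.

At a weak gate, $a_1b_1$ lies between positive constants. For $K$ large, (1) then gives opposite signs for the first equation on the faces for $T_j$. At a strong gate, $a_2b_2$ lies between positive constants and $a_1,b_1=O(\sqrt\varepsilon)$. The first and last terms of (2) are then $o(\varepsilon)$, and the conclusion is the same.

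By the Poincaré–Miranda theorem, (3) has a solution. By compactness it has one for every bi-infinite path as well. These orbits meet the small sections attached to the edges in exactly the prescribed order. They form a compact invariant set, with bounded return times, whose return map factors onto the shift of the graph. That shift has positive entropy. ∎

## § 3.

Now let $A=B$, and exclude the cases of Euler and Lagrange. By a choice of units and axes,

$$A=B=1,\quad 1/C=c=1+k,\quad r=(x,0,z),\quad x>0,\quad x^2+z^2=1,\quad kz\ge0.$$

Here $k\ne0$, and $C\le A+B$ gives $k\ge-\frac12$. Put

$$w=xM_1+zM_3,\qquad U=xN_1+zN_3,\qquad V=xN_3-zN_1,$$

so that $N_1=xU-zV$. The equations of motion give

$$\dot M_3=-xN_2,\quad \dot w=kxM_2M_3,\quad \dot M_2=V-kM_1M_3,\quad \dot V=UM_2-N_2(w+kzM_3), \tag{1}$$

$$\dot N_1=cN_2M_3-N_3M_2,\quad \dot N_2=N_3M_1-cN_1M_3,\quad \dot N_3=N_1M_2-N_2M_1, \tag{2}$$

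$$\ddot N_3=\chi M_3+N_3(U-|M|^2)-z, \tag{3}$$

$$N_1w+VM_3+xN_2M_2=x\chi. \tag{4}$$

Let $\sigma$ change the signs of $M_1,M_3,N_2$. It commutes with the flow and changes the sign of $\chi$. Let $R$ change the signs of $M_2,N_2$. It reverses time and preserves $\chi$.

On $X_0$, the upper equilibrium $O=(0,r)$ has energy $1$. Near it

$$H-1=\tfrac12(\dot V^2-V^2)+\tfrac1{2\rho^2}(\dot N_2^2-\rho^2N_2^2)+\cdots,\qquad \rho^2=1+kx^2\ne1.$$

Its exponents are $\pm1,\pm\rho$. The gates may be marked by the sign of $V$ or of $N_2$. The weak gates are those of $V$ if $k>0$, and those of $N_2$ if $k<0$. The map $R$ preserves each gate of $V$ and exchanges those of $N_2$. The substitution $M\mapsto M-\chi N$ identifies $X_\chi$ with $X_0$, and $O$ continues analytically to a saddle $O_\chi$ for small $\chi$.

The invariant surface $\Pi=\{M_1=M_3=N_2=0\}\subset X_0$ carries the pendulum motions. It contains two homoclinic orbits, $\gamma_+$ and $\gamma_-=R\gamma_+$. On $\gamma_+$,

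$$M_2=2\operatorname{sech}t,\qquad V=\dot M_2,\qquad U=1-2\operatorname{sech}^2t.$$

Let $m,\omega,n$ be variations of $M_3,w,N_2$ along $\gamma_\pm$, and let $\kappa$ be the variation of $\chi$. Then

$$\dot m=-xn,\qquad \dot\omega=kxM_2m,\qquad N_1\omega+Vm-M_2\dot m=x\kappa. \tag{5}$$

Put $p=kx^2$, $q=kxz$ and $\omega=\kappa+M_2\varphi$. On $\gamma_+$, elimination of $m$ gives

$$\ddot\varphi=(1+Q)\varphi+\kappa\,(q\tanh t-p\operatorname{sech}t), \tag{6}$$

$$Q=kxN_1=p-2p\operatorname{sech}^2t+2q\operatorname{sech}t\tanh t.$$

If $\gamma_+$ is not transversal, then (5) with $\kappa=0$ has a nonzero solution decaying at both ends, and so has (6).

For the rest of this paragraph take $\chi=0$, $H=1$. If $N_2=\dot N_2=0$, then

$$N_3M_1-cN_1M_3=0,\qquad N_1M_1+N_3M_3=0,$$

so the point lies in $\Pi$. Therefore $\Sigma=\{N_2=0\}\setminus\Pi$ is transversal to the flow. The position of $N$ on its great circle and the value of $M_2$ are local coordinates on $\Sigma$.

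By $\sigma$-symmetry, $N_2$ vanishes on the local unstable manifold exactly along $\Pi$. Consider the orbits of $W^u$ on which $N_2<0$ near $t=-\infty$. They are parametrised by an open interval whose ends correspond to $\gamma_\pm$.

Each of these orbits reaches $\Sigma$. Otherwise $M_3$ would increase to a positive limit. On the limit set we would have $N_2\equiv0$, so that set would lie in $\Pi$, where $M_3=0$.

The first points of intersection form an analytic arc $\mathcal C\subset\Sigma$, on which $M_3>0$.

**(II)** *The function $M_2$ is positive near the end of $\mathcal C$ corresponding to $\gamma_+$, and negative near the other end. Every point at which it changes sign lies on a crossing homoclinic orbit $\Gamma=R\Gamma$, and $\sigma\Gamma$ is a different crossing orbit.*

*Proof.* Take the solution of (5), with $\kappa=0$, which decays at $-\infty$ and has $n<0$ there. Then $n$ must vanish somewhere. Otherwise $m,\dot m>0$ for all time. But when $\gamma_\pm$ passes through $N=(0,0,\mp1)$, the last equation of (5) gives $\dot m=-xm/|M_2|$.

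Zeros of $n$ are simple. Hence the two ends of $\mathcal C$ tend to the points of $\gamma_\pm$ given by the first zero of $n$. This proves the assertion about signs, and it shows that $\mathcal C$ is closed in $\Sigma$.

Next, $\mathcal C$ and $R\mathcal C\subset W^s$ have no common subarc. If they had one, these connected closed analytic curves would coincide. On $\gamma_+$, the first zero of the solution decaying at $-\infty$ would then be the last zero of the solution decaying at $+\infty$. The two solutions would be proportional, and $\dot m$ would have exactly one zero. Thus $m$ would have constant sign. By (5), $\omega$ would be strictly monotone, although it tends to zero at both ends.

Finally, $R$ acts on $\Sigma$ as reflection in the line $M_2=0$. Where $\mathcal C$ crosses this line transversally, $\mathcal C$ and $R\mathcal C$ are graphs over $M_2$ whose difference is odd. Where it crosses tangentially, they are the graphs of a function that changes sign and of its negative. In both cases they cross.

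The orbits $\Gamma$ and $\sigma\Gamma$ are different, because $M_3$ has opposite signs on them. ∎

## § 4.

Let $k>0$. The orbit $\Gamma$ of (II) departs through a weak gate unless it lies in the strong unstable curve. If it does depart through a weak gate, then it returns through the same gate, and $\sigma\Gamma$ does the same, since $R$ and $\sigma$ preserve $V$. By (I), the body is then chaotic on $X_0$ and on $X_\chi$ for all small $\chi$.

It is therefore enough to find a change of sign of $M_2$ on $\mathcal C$ away from the strong orbit. This can be done in two cases.

**First case: $z>0$.** I claim that on the strong orbit $M_2>0$ up to and including the first zero $t_1$ of $N_2$.

This orbit is a power series in $\zeta=e^{\rho t}$, on which $\sigma$ acts by $\zeta\mapsto-\zeta$. Normalise $M_3=\zeta+O(\zeta^3)$. Then $w=O(\zeta^3)$, and (1), (3) of § 3 give, up to $O(\zeta^4)$,

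$$V=\frac{kz(2\rho^2+1)}{x(4\rho^2-1)}\zeta^2,\qquad M_2=\frac{3kz\rho}{x(4\rho^2-1)}\zeta^2,\qquad N_3=z-\frac{z(\rho^2+2)}{2x^2(4\rho^2-1)}\zeta^2.$$

So initially $V>0$, $M_2>0$, $\dot N_3<0$.

Suppose that $M_2$ has a first zero $t_*\le t_1$. Then $M_2>0>N_2$ for $t<t_*$, and $M_3,w>0$ for $t\le t_*$. By (4) of § 3,

$$N_1w+VM_3=0\quad\text{at }t_*. \tag{1}$$

*We have $N_1(t_*)\le0$.* At any earlier zero of $N_1$, the relation $\chi=0$ gives

$$N_2\dot N_1=M_3(cN_2^2+N_3^2)>0,$$

so $\dot N_1<0$ there. If $N_1(t_*)>0$, then $N_1$ was therefore always positive. In that event $V$ has no zero before $t_*$. Indeed, at its first zero we would have $U=N_1/x>0$, and hence

$$\dot V=UM_2-N_2(w+kzM_3)>0.$$

Thus $V(t_*)\ge0$, which contradicts (1). So $N_1(t_*)\le0$, and (1) now gives $V(t_*)\ge0$.

*We have $M_1(t_*)<0$.* If $\dot N_3<0$ on $(-\infty,t_*]$, this follows from $\dot N_3(t_*)=-N_2M_1$.

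Otherwise consider the first zero of $\dot N_3$. There $N_3<z$ and $\ddot N_3\ge0$. Equation (3) of § 3 gives $\ddot N_3\le N_3-z$ whenever $N_3\ge0$, so $N_3<0$ at this moment. Consequently

$$N_1M_2=N_2M_1,\qquad N_1M_1+N_2M_2=-N_3M_3>0.$$

The vector $(M_1,M_2)$ is thus a positive multiple of the nonzero vector $(N_1,N_2)$. Since $M_2\ge0\ge N_2$, both second components vanish. The moment in question is therefore $t_*$, and there $N_1<0$ and $M_1<0$.

It follows that $\dot M_2(t_*)=V-kM_1M_3>0$, which is impossible at a first zero. The claim is proved. The change of sign supplied by (II) is therefore not on the strong orbit.

**Second case: $z=0$, $c>4$.** This is Bolotin's case, and it admits a short proof here. Put

$$\nu=c^{-1/2},\qquad \ell=2\nu^2,\qquad s=t/\nu.$$

For $z=0$ and any $c>1$, the strong orbit is the equatorial pendulum motion

$$\Gamma_0:\quad M_1=M_2=N_3=0,\quad M_3=2\nu\operatorname{sech}s,\quad N_1=1-2\operatorname{sech}^2s.$$

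By (3) of § 3, the variation $y$ of $N_3=V$ along it satisfies

$$y''=\bigl(\nu^2-\ell(\ell+1)\operatorname{sech}^2s\bigr)y+2\kappa\nu^3\operatorname{sech}s. \tag{2}$$

Take $\kappa=0$ and $y\sim e^{\nu s}$ at $-\infty$. With $\psi=\operatorname{sech}^\ell s$,

$$(y'\psi-y\psi')'=(\nu^2-\ell^2)y\psi.$$

For $c>4$ we have $\nu>\ell$. Hence $y/\psi$ increases, and $y'(0)>0$.

On $\Sigma$ we have $\dot N_3=N_1M_2$, and $N_1=-1$ at the point of $\Gamma_0$. So $M_2<0$ at the points of $\mathcal C$ near $\Gamma_0$ whose orbits depart through the weak gate $+$. This half of $\mathcal C$ ends at $\gamma_+$, where $M_2>0$. It therefore contains a change of sign.

## § 5.

In the next two cases an orbit which uses the strong gates for $\chi=0$ acquires a weak gate for $\chi\ne0$.

A branch of the strong unstable curve is given by a function of $e^{\mu(\chi)t}$ which is analytic in this argument and in $\chi$. If it coincides with the continuation of a transversal homoclinic orbit for a sequence of nonzero values $\chi\to0$, it does so for all small $\chi$. In each case I differentiate this identity at $\chi=0$ and reach a contradiction.

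**Third case: $z=0$, $1<c<4$, $c\ne2$.** Recall the Pöschl–Teller criterion. For $\nu,\ell>0$, the equation

$$y''=\bigl(\nu^2-\ell(\ell+1)\operatorname{sech}^2s\bigr)y$$

has a nonzero solution decaying at both ends exactly when $\ell-\nu$ is a nonnegative integer.

For $\gamma_\pm$, we have $1+Q=\rho^2-2k\operatorname{sech}^2t$, and $2k<\rho(\rho+1)$ because $c<4$. For $\Gamma_0$, we have $\ell-\nu=2\nu^2-\nu\in(0,1)$. All three orbits are therefore transversal and continue to small $\chi$. The continuations of $\gamma_\pm$ form a cycle of length two on the weak gates. The continuation $\Gamma_\chi$ of $\Gamma_0$ is $R$-symmetric by uniqueness.

Suppose that $\Gamma_\chi$ were the strong orbit. Since $N_3=0$ at $O_\chi$, differentiation would give a solution of (2) of § 4 with $\kappa=1$ and $y=O(|s|e^s)$ at $-\infty$. Symmetry would give $y'(0)=0$.

As $\nu<1$, only one solution has this decay. For $s<0$ it is

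$$y=\sum_{j\ge0}\alpha_j\operatorname{sech}^{2j+1}s,$$

where

$$(1-\nu^2)\alpha_0=2\nu^3,\qquad \bigl((2j+1)^2-\nu^2\bigr)\alpha_j=\bigl(2j(2j-1)-\ell(\ell+1)\bigr)\alpha_{j-1}.$$

Here $\frac12<\ell<2$, and $\ell=1$ only for $c=2$. Thus the series terminates precisely in Kowalevski's case. Otherwise

$$\alpha_j/\alpha_{j-1}=1-\frac3{2j}+O(j^{-2}),$$

so $\alpha_j\sim\alpha j^{-3/2}$ with $\alpha\ne0$. As $s\uparrow0$,

$$y'=-\tanh s\sum_j(2j+1)\alpha_j\operatorname{sech}^{2j+1}s\longrightarrow2\alpha\sqrt\pi\ne0.$$

This is the contradiction.

For small $\chi\ne0$, the orbit $\Gamma_\chi$ therefore departs through a weak gate, and by symmetry it returns through one. It supplies a third edge, and (I) applies.

**Fourth case: $-\frac12\le k<0$, with $z$ arbitrary.** Now $\rho<1$, and the strong unstable curve consists of $\gamma_\pm$. The orbits $\Gamma,\sigma\Gamma$ of (II) form a cycle of length two on the weak gates, and such a cycle persists for small $\chi$.

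Since $|Q|\le\frac12$, the homogeneous equation (6) of § 3 has no nonzero solution decaying at both ends. Thus $\gamma_+$ is transversal and continues to an orbit $\gamma_\chi$. The same equation has a positive solution $\varphi_s$ which decays at $+\infty$ and, together with its derivative, is $O(e^{\rho|t|})$ at $-\infty$.

Suppose that $\gamma_\chi$ lay in the strong unstable curve. Differentiation would give a bounded solution of (5) of § 3 with $\kappa=1$, such that

$$m=\mathrm{const}+O(|t|e^t)\qquad(t\to-\infty).$$

The last equation of (5) gives $\omega(\pm\infty)=1$. Integrate $\dot\omega=kxM_2m$ from either end, and use

$$\dot\varphi=kxm+\varphi\tanh t.$$

We find that $\varphi,\dot\varphi$ are bounded. We also find that, at $-\infty$, both $\dot\varphi$ and the difference between $\varphi$ and its limit are $O(|t|e^t)$. By (6), that limit is $q/(1+p)$.

The function $\psi=\varphi-q/(1+p)$ satisfies $\ddot\psi-(1+Q)\psi=F$, where

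$$F=\operatorname{sech}t\left[-p+qe^t+\frac{2q}{1+p}\bigl(q\tanh t-p\operatorname{sech}t\bigr)\right].$$

We have $p<0\le q$. The bracket is therefore at least

$$-p-\frac{2q^2}{1+p}=\frac{|p|\bigl(1-|k|(1+z^2)\bigr)}{1+p}>0.$$

On the other hand, since $\rho<1$,

$$\int_{-\infty}^{\infty}F\varphi_s\,dt=\bigl[\dot\psi\varphi_s-\psi\dot\varphi_s\bigr]_{-\infty}^{\infty}=0,$$

a contradiction.

Hence $\gamma_\chi$ departs through a weak gate for small $\chi\ne0$. If it also arrives through a weak gate, it is a third edge. If it arrives through a strong gate, then $R\gamma_\chi$ departs through that same gate and arrives through a weak one. The two transversal orbits then form an additional path between weak gates.

In both situations the graph has two cycles with a common gate. Moreover $\mu/\lambda$ is close to $1/\rho\le\sqrt2<\frac32$. So (I) applies.

## § 6.

Apart from Kowalevski's, the only symmetric body still untreated is that of Goryachev and Chaplygin: $z=0$, $c=4$. Here I use Melnikov's method. The function

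$$K=M_3(M_1^2+M_2^2)-M_1N_3$$

satisfies

$$\dot K=-\chi M_2. \tag{1}$$

The classical separation of variables on $X_0$ can be written as follows. For $(Z_1,Z_2)\in\mathbb C^2\setminus\{0\}$, put $u=|Z_1|^2$, $v=|Z_2|^2$, and

$$M_2+iM_1=Z_1\bar Z_2,\qquad M_3=\frac{u-v}2,$$

$$N=\frac{\bigl(\operatorname{Re}(Z_1^2+Z_2^2),\ \operatorname{Im}(Z_2^2-Z_1^2),\ 2\operatorname{Im}(Z_1Z_2)\bigr)}{u+v}.$$

This is a double covering of $X_0\setminus\{M=0\}$, identifying $(Z_1,Z_2)$ with $(-Z_1,-Z_2)$. Let

$$F(Z)=\tfrac12|Z|^6-h|Z|^2+\operatorname{Re}Z^2.$$

Substitution shows that $H=h$ means $F(Z_1)+F(Z_2)=0$, and that then $K=F(Z_1)$. With $dt=(u+v)\,d\tau$, each of $Z_1,Z_2$ obeys

$$Z'=i\left[\left(\tfrac32|Z|^4-h\right)Z+\bar Z\right].$$

Take $h=1+\frac32e^2$, with $e>0$ small. The function $F$ has saddles $\pm\sqrt e$ on the level $-e^3$. Let $Z_1(\tau)$ be the outer separatrix in the upper half-plane, running from $\sqrt e$ to $-\sqrt e$. The level $F=e^3$ is a single oval, traversed counterclockwise by a solution $Z_2(\tau)$ of period $4\Theta$, with

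$$Z_2(\tau+2\Theta)=-Z_2(\tau).$$

Start both solutions on the positive imaginary axis. Then $Z_j(-\tau)=-\overline{Z_j(\tau)}$.

The solution $(\sqrt e,Z_2)$ is a hyperbolic periodic orbit. The solutions $(Z_1(\tau),Z_2(\tau+s))$ form a cylinder homoclinic to it, along which $dK\ne0$ on the energy level.

By (1), for small $\chi$ the two sheets of this cylinder differ in $K$ by $-\chi(I(s)+o(1))$, where

$$I(s)=\lim\int M_2\,dt.$$

The limit is over longer and longer segments whose ends tend to one and the same point of the periodic orbit. It exists because the integral of $M_2$ over that orbit is zero.

Since $I(s+2\Theta)=-I(s)$, it is enough to show that $I(0)\ne0$. By symmetry,

$$I(0)=2\lim_{j\to\infty}\int_0^{(4j+1)\Theta}\operatorname{Re}(Z_1\bar Z_2)(u+v)\,d\tau. \tag{2}$$

On $[0,\Theta]$ both variables lie in the second quadrant, so the integrand is nonnegative. As $e\to0$, both converge on $[0,1]$ to the solution starting at $i\sqrt2$. The contribution of $[0,\Theta]$ is thus bounded below by a positive constant.

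To estimate the rest, use

$$u'^2=2(u-e)^2(u+2e)\left((h+1)u-\tfrac12u^3-e^3\right),$$

$$v'^2=2(v+e)^2(v-2e)\left((h+1)v-\tfrac12v^3+e^3\right).$$

The first excursion of each variable above $1$ takes bounded time. Below $1$,

$$|u'|\asymp u(u-e),\qquad |v'|\asymp v^{3/2}(v-2e)^{1/2}.$$

It follows that $\Theta\asymp e^{-1}$, that $u=O(e)$ for $\tau\ge\Theta$, and that

$$\int_0^{4\Theta}v^{1/2}\,d\tau=O(e^{-1/2}),\qquad \int_0^{4\Theta}v^{3/2}\,d\tau=O(1).$$

The functions $Z_2$ and $vZ_2$ have mean zero. Their primitives are therefore $O(e^{-1/2})$ and $O(1)$ respectively.

For $\tau\ge\Theta$, the point $Z_1$ traverses once an arc of a sextic inside a disc of radius $O(e^{1/2})$. Hence the supremum and total variation are $O(e^{1/2})$ for $Z_1$, and $O(e^{3/2})$ for $uZ_1$.

Integration by parts now bounds the contribution of $\tau\ge\Theta$ to (2) by $O(e^{1/2})$. Thus $I(0)>0$ for small $e$.

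For small $\chi\ne0$, and $h$ in a fixed interval, the analytic separatrices therefore cross topologically. A topological crossing of the stable and unstable manifolds of a hyperbolic periodic orbit implies positive entropy (Burns and Weiss, *Comm. Math. Phys.* 172 (1995), 95–118).

## § 7.

It remains to treat distinct moments, say $J_1>J_2>J_3$, with $r\ne0$. The splitting used here is due to Kozlov and Ziglin. I include the argument so that the theorem covers every body, including that of Hess.

Fix $\chi$ and let $h$ be large. Rescaling $M$ and time replaces $h,r,\chi$ by $J_2/2$, $\epsilon r$, $\sqrt\epsilon\,\chi$, where $\epsilon=J_2/(2h)$. At $\epsilon=0$ there are two hyperbolic periodic orbits, with $M=\pm e_2$. They are joined by the separatrices

$$M=d\operatorname{sech}\nu t+e_2\tanh\nu t,\qquad N=b\cos g+(M\times b)\sin g,\qquad g=g_0-J_2t.$$

Here $d\perp e_2$ is a unit vector with $d\cdot Jd=J_2$, $b=d\times e_2$, and $\nu^2=(J_1-J_2)(J_2-J_3)$. The separatrices lie over two planes, one for each direction of travel between the periodic orbits.

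We have $\frac{d}{dt}\frac12|M|^2=\epsilon\,r\cdot(M\times N)$. By the energy integral, the mean of $|M|^2$ on either perturbed periodic orbit is $1+o(\epsilon)$. The Melnikov function is therefore the Abel-summed integral

$$\int r\cdot(M\times N)\,dt=\frac\pi{|\nu|}\left(\frac{(r\cdot d)\sin g_0}{\sinh\beta}-\frac{r_2\cos g_0}{\cosh\beta}\right),\qquad \beta=\frac{\pi J_2}{2\nu}.$$

It has simple zeros unless $r\parallel b$. If $r$ is perpendicular to neither plane, we obtain a transversal heteroclinic cycle and hence a horseshoe.

Otherwise we are in the case of Hess. The relation $M\cdot r=0$ is invariant, so the connections over one plane persist exactly. Those over the other plane split transversally. For a return map $\Phi$ along one such cycle, with saddles $p_\pm$, we may suppose that a branch of $W^u(p_-)$ coincides with a branch of $W^s(p_+)$, and that the next branch of $W^u(p_+)$ crosses $W^s(p_-)$ transversally.

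At this crossing take a small rectangle with base on $W^s(p_-)$, lying on the inner side of the cycle. Choose it so that an arc of $W^u(p_+)$ crosses it from base to top, avoiding its sides.

Linearise $\Phi$ by $C^1$ charts at both saddles. A point of the rectangle at small height $y$ reaches a fixed fundamental segment of $W^u(p_+)$, to within $O(y)$, after $\alpha\log(1/y)+O(1)$ iterations, for a constant $\alpha>0$. For a suitable $L$ and all large $j$, consider the strip

$$L^{-1}\le ye^{j/\alpha}\le L.$$

The image under $\Phi^j$ of every arc crossing this strip follows the whole chosen arc of $W^u(p_+)$, and so crosses every horizontal strip of the rectangle. Two disjoint strips of this kind form a topological horseshoe, and the entropy is positive (Kennedy and Yorke, *Trans. Amer. Math. Soc.* 353, 2001). This completes the proof of the theorem. ∎

## § 8.

**Summary.** Outside the three classical cases, the body has been shown to be chaotic on $X_\chi$ as follows. In the symmetric cases the centre of gravity is off the axis of symmetry.

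| Body | Values of $\chi$ | Proof |
|---|---|---|
| $A,B,C$ distinct | all | § 7 |
| $A=B>C$, $r_3\ne0$ | all small values, including $0$ | § 4 |
| $A=B>4C$, $r_3=0$ | all small values, including $0$ | § 4 |
| $C<A=B<4C$, $A\ne2C$, $r_3=0$ | all small nonzero values | § 5 |
| $A=B<C\le2A$ | all small nonzero values | § 5 |
| $A=B=4C$, $r_3=0$ | all small nonzero values | § 6 |

The classification of bodies is complete, but that of the individual manifolds $X_\chi$ is not. I have not decided whether symmetric bodies are chaotic for large $\chi$, nor whether the two families of § 5 are chaotic at $\chi=0$. For the latter, Ziglin's theorem still excludes a meromorphic integral.

The result can be illustrated by the mechanical construction at the end of Kowalevski's memoir. Take a body of mass $m$ with central moments $I_1,I_2,I_3$, where $I_1>I_2$. Suspend it on its first central axis, at distance $\sqrt{(I_1-I_2)/m}$ from its centre of gravity. Then

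$$A=B=I_1,\qquad C=I_1-I_2+I_3,\qquad r_3=0.$$

The condition $I_2=I_3$ gives Lagrange's case, and $I_1=2(I_2-I_3)$ gives Kowalevski's. Every other body suspended in this way has chaotic motions.
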